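\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Schr\"odinger convergence for H\"older data]{Schr\"odinger convergence for H\"older data and $L^1$ means of Fourier transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} It is shown that $1/6$ is the critical exponent in Carleson's convergence problem for the Schr\"odinger equation on the line, in its original form with compactly supported H\"older continuous data. Carleson proved convergence above $1/4$ and gave a counterexample below $1/8$. The optimal $L^p$ decay rate over the parabola for Fourier transforms of one-dimensional measures is also found, for every $p$.

The counterexample is built in space-time and then made visible to the maximal function by an averaged Galilean boost, following Harris. Convergence is deduced from a weighted $L^3$ inequality, whose proof uses the Furstenberg set estimate of Ren and Wang together with refined decoupling.
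\end{abstract}
\maketitle

\section{Introduction}

For $f \in L^1(\mathbb{R})$ and $t>0$, let
\[ e^{it\Delta}f(x) = (4\pi i t)^{-1/2} \int e^{i(x-y)^2/(4t)} f(y) \, dy. \]
Let $s_\infty$ be the infimum of those $s \in (0,1)$ for which
\begin{equation} \label{conv} \lim_{t \to 0^+} e^{it\Delta} f(x) = f(x) \qquad \text{for a.e.~} x \end{equation}
whenever $f$ is compactly supported and lies in the H\"older class $C^s(\mathbb{R})$. For $1 \leq p < \infty$, define $s_p$ in the same way with $W^{s,p}(\mathbb{R})$ in place of $C^s(\mathbb{R})$.

For $1 \leq p \leq \infty$, let $\sigma_p$ be the supremum of those $\sigma$ for which
\[ \left\lVert \widehat{\nu}(R\xi, R\xi^2) \right\rVert_{L^p([-1,1], d\xi)} \leq C_{\sigma} R^{-\sigma} \]
for all $R \geq 1$ and all Borel measures $\nu$ on the unit disc satisfying $\nu(B(z,r)) \leq r$ for every ball. The following theorem determines all of these exponents.

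\begin{theorem} \label{main} \leavevmode
\begin{enumerate}[(i)]
\item \label{pos} If $s>1/6$, then \eqref{conv} holds for every compactly supported $f \in C^s(\mathbb{R})$.
\item \label{neg} There is a compactly supported $f$, lying in $C^s(\mathbb{R})$ for all $s<1/6$, with
\[ \limsup_{t \to 0^+} \left\lvert e^{it\Delta}f(x) \right\rvert = \infty \qquad \text{for a.e.~} x \in [0,1]. \]
\item \label{sob} For $1 \leq p \leq \infty$, $s_p = \max\left\{ \frac{1}{6}, \frac{1}{2p} \right\}$.
\item \label{decay} For $1 \leq p \leq \infty$, $\sigma_p = \min\left\{ \frac{1}{3}, \frac{1}{2p} \right\}$.
\end{enumerate}
\end{theorem}

The positive statements come from an inequality for the extension operator
\[ Ef(x,t) = \int e^{i(x\xi - t\xi^2/2)} f(\xi) \, d\xi. \]
A \emph{$W \times L$ parallelogram of slope $a$} is a translate of $\{ (x,t) : 0 \leq t < L, \ 0 \leq x-at < W\}$. For a finite measure $\nu$ on $\mathbb{R}^2$, write $\|\nu\|$ for its mass and put
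\[ [\nu] = \sup_P \frac{\nu(P)}{(WL)^{1/2}}, \]
where $P$ runs over the $W \times L$ parallelograms with $1 \leq W \leq L$ and slope in $[-2,2]$.

\begin{theorem} \label{weighted} Let $\epsilon>0$ and $R \geq 1$. Let $\nu$ be a finite measure on $[-R,R]^2$, and let $f$ be supported in $[-1,1]$.
\begin{enumerate}[(i)]
\item \label{affine} $\int |Ef|^3 \, d\nu \leq C_{\epsilon} R^{\epsilon} [\nu] \|f\|_2^3$.
\item \label{balls} If $\nu(B(z,r)) \leq r$ for all $z$ and all $r \geq 1$, then $\int |Ef|^3 \, d\nu \leq C_{\epsilon} R^{\epsilon} \|f\|_3^3$.
\end{enumerate}
\end{theorem}

\begin{remark} Theorem~\ref{main} does not decide the endpoint $s=1/6$. Part \eqref{decay} is proved only for the parabola, since exact affine symmetries are used throughout. \end{remark}

In \cite{carleson}, Carleson proved that $1/8 \leq s_\infty \leq 1/4$. His positive argument applies to $H^{1/4}$, and Dahlberg and Kenig \cite{DK} showed that $s_2 = 1/4$. Their example concentrates on a short interval, so it says nothing about H\"older data. Sharp results on the line for $1 \leq p \leq 2$ were obtained recently by Pan, Sun and Tan \cite{PST}, and the new part of Theorem~\ref{main}\eqref{sob} is the range $p>2$.

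The decay problem goes back to Wolff \cite{wolff}, who solved it for circular means with $p \geq 2$ and related the case $p=1$ to Furstenberg sets. The closest earlier work is due to Wu \cite{wu}. He proved weighted $L^2$ estimates for the broad part of $Ef$ and applied them to the Schr\"odinger maximal function and to circular means. For one-dimensional measures he reached the sharp rate $1/(2p)$ for $9/5 \leq p \leq 2$, and hence the rate $5/18$ for smaller $p$. In terms of \eqref{conv}, this rate corresponds to $s>2/9$. I do not know of any better bound.

A counterexample to \eqref{conv} needs a solution which is large on a set with a large projection to the $x$-axis. The lattice sets on which bounded data interfere most strongly have very small projections. Harris \cite{harris}, developing an argument of Luc\`a and Rogers \cite{LR}, showed that this obstruction is only apparent for $L^2$ data. A Galilean boost tilts the projection, and after averaging over the velocity, Kaufman's proof of the Marstrand projection theorem \cite{kaufman} applies to any one-dimensional set in space-time. The starting point here is that a boost multiplies the data by a character, so it also preserves the support and the $L^\infty$ norm. The H\"older problem is therefore governed by arbitrary one-dimensional measures in space-time, with no graph condition. This gives the counterexample, and it identifies Theorem~\ref{weighted}\eqref{balls} as the inequality to prove. A second average over a symmetry, again used to lower an energy, appears in Lemma~\ref{translates}.

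Theorem~\ref{weighted}\eqref{affine} is proved by studying near-extremisers. If both the measure and the set of wave packets have dimension at least $3/2$, then a Fourier energy estimate and refined decoupling suffice. Otherwise the theorem of Ren and Wang \cite{RW} shows that either most points see few directions, or most packets meet the measure at few times. In both cases a smaller scale carries too large a constant. The pairing of refined decoupling with Furstenberg estimates is due to Wang and Wu \cite{WW}. The quantity $[\nu]$ resembles the conditions in Oberlin's work on affine dimension \cite{oberlin}.

When a sequence $R \to \infty$ has been fixed, $A \lessapprox B$ means $A \leq R^{o(1)}B$, and $A \approx B$ means $A \lessapprox B \lessapprox A$.

\section{Proof of divergence} \label{divsection}

This section proves Theorem~\ref{main}\eqref{neg} and the lower bounds in Theorem~\ref{main}\eqref{sob}. The example places a copy of the lattice solution of \cite{BBCRV} at each point of a Szemer\'edi--Trotter grid of beams. Related lattice examples for Fourier decay occur in \cite{wolff, wu}, and no novelty is claimed for these ingredients.

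\begin{proof}[Proof of \eqref{neg} of Theorem~\ref{main}] Write $e(y) = e^{2\pi i y}$ and $S_t = e^{it\Delta/(2\pi)}$. The Galilean identity is
\begin{equation} \label{galilean} S_t\left( e(\theta \, \cdot) g \right)(x) = e(x\theta - t\theta^2) (S_t g)(x-2t\theta). \end{equation}
Fix $\phi \in C_c^{\infty}((-1/2,1/2))$ with $0 \leq \phi \leq 1$ and $\phi = 1$ near $0$. The function $v(y,t) = S_t\phi(y)$ satisfies
\begin{equation} \label{beam} |v(y,t) - \phi(y)| \lesssim |t| (1+|y|)^{-2}, \qquad |t| \leq 1. \end{equation}
Let $N = 2^k$ be large, let $R = N^6$, and put
\[ F(x) = \sum_{l=0}^{N-1} \sum_{|j| \leq 2N^2} e(lx/N) \, \phi\left(N^{-3}x + l - jN\right). \]
The summands have disjoint supports in $[-3R,3R]$, so $|F| \leq 1$ and $|F'| \lesssim 1$. By \eqref{galilean},
\begin{equation} \label{evolution} S_tF(x) = \sum_l e\left( \frac{lx}{N} - \frac{tl^2}{N^2} \right) \sum_j v\left( \frac{x}{N^3} - \frac{2tl}{N^4} + l - jN, \frac{t}{R} \right). \end{equation}
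For a small absolute constant $c>0$, let $X$ consist of the points
\[ \left( mN^4 + aN, \ \tfrac{1}{2}N^4 + nN^5 + bN^2 \right), \]
where $m,a,n,b$ are integers with
\[ 0 \leq m < N^2, \qquad 0 \leq a < cN^2, \qquad cN/2 \leq n < cN, \qquad 0 \leq b < cN. \]
Suppose that $(x,t) \in X + ([0,c] \times \{0\})$. Each exponential in \eqref{evolution} is then $1+O(c)$. The first argument of $v$ is $(m-2nl-j)N + O(c)$, and the second is $O(c)$. Since $|m-2nl| \leq 2N^2$, each inner sum is $1+O(c)$ by \eqref{beam}. Hence
\begin{equation} \label{large} |S_tF(x)| \geq N/2. \end{equation}

The set $X$ has $\sim R$ points. A ball of radius $r$ contains $\lesssim (1+r/N)(1+r/N^2)$ of them if $1 \leq r \leq N^3$, and $\lesssim N^3(1+r/N^4)(1+r/N^5)$ of them if $N^3 \leq r \leq R$. Both bounds are $\lesssim r$. Let $\Pi_{\theta}(x,t) = x+2t\theta$. Then
\[ \int_0^1 \#\left\{ (z,z') \in X^2 : |\Pi_{\theta}z - \Pi_{\theta}z'| \leq 1 \right\} d\theta \lesssim \sum_{z,z' \in X} \frac{1}{1+|z-z'|} \lesssim R \log R. \]
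By Cauchy--Schwarz, there is a $\theta \in [0,1]$ for which $\Pi_{\theta}X + [0,c]$ has measure $\gtrsim R/\log R$. Let
\[ g_k(x) = N^{-1} e(\theta R x) F(Rx), \qquad E_k = R^{-1}\left( \Pi_{\theta} X + [0,c] \right) \subseteq [0,2]. \]
Then $g_k \in C_c^{\infty}([-3,3])$, $\|g_k\|_{C^s} \lesssim 2^{k(6s-1)}$ and $|E_k| \gtrsim 1/k$. By \eqref{galilean} and \eqref{large},
\begin{equation} \label{onescale} \text{for each } x \in E_k \text{ there is a } t \sim R^{-1} \text{ with } \left\lvert e^{it\Delta} g_k(x) \right\rvert \geq 1/2. \end{equation}

The scales are combined as in Stein's maximal principle \cite{stein}. Choose $x_k$ independently and uniformly in $[-2,1]$. Since $\sum |E_k| = \infty$, the Borel--Cantelli lemma and Fubini's theorem give a choice for which a.e.~$x \in [0,1]$ lies in infinitely many of the sets $E_k + x_k$. Let
\[ f = \sum_k \varepsilon_k \, k \, g_k(\cdot - x_k), \]
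with independent random signs $\varepsilon_k$. This function is compactly supported and lies in $C^s$ for every $s<1/6$.

If $x \in E_k + x_k$ and $t$ is given by \eqref{onescale}, then flipping $\varepsilon_k$ shows that $|e^{it\Delta}f(x)| \geq k/2$ with probability at least $1/2$. Thus for a.e.~$x \in [0,1]$, the event $\limsup_{t \to 0^+} |e^{it\Delta}f(x)| = \infty$ has probability at least $1/2$. It is a tail event, because each $g_k$ has a bounded evolution, so it has probability one. Fubini's theorem now gives a suitable choice of signs. \end{proof}

It follows that $s_p \geq 1/6$ for all $p$. For the bound $s_p \geq 1/(2p)$, apply the last two paragraphs to the Dahlberg--Kenig functions $g_k(x) = e^{i\lambda x}\phi(\lambda^{1/2}x)$ with $\lambda = 2^k$. These satisfy $\|g_k\|_{W^{s,p}} \lesssim \lambda^{s-1/(2p)}$, and $|e^{it\Delta}g_k(2\lambda t)| \geq 1/2$ for $0<t<c/\lambda$.

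\section{Proof of the incidence estimates}

In the next three statements, points $(x,t)$ and parameters $(b,a)$ of lines $x = b+at$ lie in a fixed bounded set, on which constants may depend. The point and the line are \emph{$\rho$-incident} if $|x-b-at| \leq \rho$. Up to the sign of the slope, this relation is symmetric in points and lines.

Let $\delta$ be dyadic. For a set $\mathcal{L}$ of lines, $|\mathcal{L}|_{\delta}$ is the number of dyadic $\delta$-squares meeting its set of parameters. The \emph{$(\delta,s)$-content} of a subset of $\mathbb{R}$ or $\mathbb{R}^2$ is the infimum of $\sum \ell(Q)^s$ over its covers by dyadic cubes with side lengths $\ell(Q) \in [\delta,1]$. Let
\[ \gamma(s,\alpha) = \min\left\{ s+\alpha, \ \frac{3s+\alpha}{2}, \ 1+s \right\}. \]

\begin{theorem}[{\cite[Theorem~4.1]{RW}}] \label{renwang} Given $0<s \leq 1$, $0<\alpha \leq 2$ and $\epsilon>0$, there is an $\eta>0$ such that the following holds for small $\delta$. Let $X$ have $(\delta,\alpha)$-content at least $\delta^{\eta}$. Suppose that for each $z \in X$, the slopes of the lines of $\mathcal{L}$ which are $\delta$-incident to $z$ have $(\delta,s)$-content at least $\delta^{\eta}$. Then $|\mathcal{L}|_{\delta} \geq \delta^{\epsilon - \gamma(s,\alpha)}$. \end{theorem}

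The statement in \cite{RW} is for $(\delta,\alpha,\delta^{-\eta})$-sets of squares and $(\delta,s,\delta^{-\eta})$-sets of tubes. The form above follows from it by the discrete Frostman lemma \cite[Proposition~A.1]{FO} and pigeonholing.

\begin{lemma} \label{translates} Given $0<s \leq 1$, $0 \leq \alpha \leq 2$ and $\epsilon>0$, there is an $\eta \in (0,1)$ such that the following holds for small $\delta$. Let $\mu$ be a probability measure with $\mu(B(z,r)) \leq Ar^{\alpha}$ for $r \geq \delta$. Suppose that for $\mu$-a.e.~$z$, the slopes of the lines of $\mathcal{L}$ which are $\delta^{1-\eta}$-incident to $z$ have $(\delta,s)$-content at least $\delta^{\eta}$. Then
\[ |\mathcal{L}|_{\delta} \geq A^{-1} \delta^{\epsilon - \gamma(s,\alpha)}. \]
\end{lemma}

\begin{proof} Note that $A \gtrsim 1$. If $\alpha=0$, the lines incident to one point suffice. Otherwise let $\mu'$ be the average of $J = \lceil A \rceil$ translates of $\mu$ by independent uniform vectors in $[0,1]^2$, and consider the energy
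\[ \iint (\delta + |z-z'|)^{-\alpha} \, d\mu'(z) \, d\mu'(z'). \]
The diagonal pairs of translates contribute $\lesssim J^{-1}A\log(1/\delta)$, and the other pairs contribute $\lesssim \log(1/\delta)$ in expectation. Fix translates for which the energy is $\lesssim \log(1/\delta)$. If disjoint dyadic squares $Q$ of side at least $\delta$ cover a set of full $\mu'$-measure, then
\[ 1 \leq \sum_Q \frac{\mu'(Q)^2}{\ell(Q)^{\alpha}} \sum_Q \ell(Q)^{\alpha} \lesssim \log(1/\delta) \sum_Q \ell(Q)^{\alpha}. \]
Any such set therefore has $(\delta,\alpha)$-content $\gtrsim 1/\log(1/\delta)$. Let $\mathcal{L}'$ be the union of the corresponding translates of $\mathcal{L}$, together with all of their shifts in $b$ by at most $\delta^{1-\eta}$. Then $|\mathcal{L}'|_{\delta} \lesssim A \delta^{-\eta} |\mathcal{L}|_{\delta}$. Apply Theorem~\ref{renwang} to $\mathcal{L}'$ with $\epsilon/2$ in place of $\epsilon$, taking $\eta < \epsilon/4$. \end{proof}

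The next lemma is a known case of the incidence bounds of Fu and Ren \cite{FR}, up to the logarithm. A short proof by Fourier energy is included.

\begin{lemma} \label{threehalves} Let $\mu$ and $\omega$ be probability measures on points and on lines, each giving mass at most $Ar^{3/2}$ to every ball of radius $r \geq \delta$. Then the $\delta$-incident pairs have $(\mu \times \omega)$-measure $\lesssim A\delta\log(1/\delta)$. \end{lemma}

\begin{proof} Majorising $1_{[-1,1]}$ by a function with Fourier support in $[-1,1]$ bounds this measure by
\[ C\delta \int_{|r| \leq 1/\delta} |\mathcal{J}(r)| \, dr, \qquad \mathcal{J}(r) = \iint e^{ir(x-b-at)} \, d\mu(x,t) \, d\omega(b,a). \]
Let $|r| \sim \rho \geq 1$, and let $\chi$ be a smooth cutoff equal to $1$ on the relevant ranges of $a$ and $t$. The function $\chi(a)\chi(t)e^{-irat}$ changes by $O(\rho^{-2})$ when its frequencies in each variable are smoothly restricted to $[-C\rho,C\rho]$. As a kernel on $L^2(\mathbb{R})$, it has norm $\lesssim \rho^{-1/2}$ by Plancherel. Hence
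\[ |\mathcal{J}(r)| \lesssim \rho^{-1/2} \left\lVert \widehat{\mu}(-r, \cdot) \right\rVert_{L^2([-C\rho,C\rho])} \left\lVert \widehat{\omega}(r,\cdot) \right\rVert_{L^2([-C\rho,C\rho])} + \rho^{-2}. \]
For $\rho \lesssim 1/\delta$, the ball condition gives $\int_{B(0,C\rho)} |\widehat{\mu}|^2 \lesssim A\rho^{1/2}$, and likewise for $\omega$. By Cauchy--Schwarz, each dyadic range of $r$ contributes $\lesssim A$ to the integral of $|\mathcal{J}|$. \end{proof}

For dyadic $1 \leq W \leq L$, let $\mathcal{P}(W,L)$ consist of the parallelograms $\{ t \in J, \ x-at \in I\}$, where $I$ and $J$ are dyadic intervals of lengths $W$ and $L$, and $a \in (W/L)\mathbb{Z} \cap [-2,2)$. Those of a given slope tile the plane. For dyadic $K \geq 1$, let $D(K)$ be the least constant such that
\begin{equation} \label{Ddef} N^{3/2} \|\nu\| \leq D(K) \, \#\mathcal{P} \, (WL)^{1/2} \end{equation}
whenever $[\nu] \leq 1$, $L = KW$, $\mathcal{P} \subseteq \mathcal{P}(W,L)$, and $\nu$-a.e.~point lies in at least $N$ members of $\mathcal{P}$. Since
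\begin{equation} \label{Dtrivial} N\|\nu\| \leq \#\mathcal{P} \, (WL)^{1/2} \end{equation}
and $N \leq 4K$, the constant $D(K)$ is at most $2K^{1/2}$.

\begin{lemma} \label{pruning} Let $[\nu] \leq 1$. Suppose that each point $z$ is measurably assigned a set $\mathcal{N}(z)$ of $N$ dyadic subintervals of $[-2,2)$ of length $1/K$. Let $\mathcal{S}$ be a finite set of dyadic shapes $(W,L)$, and let
\[ \Gamma = C (\#\mathcal{S})^{5/2} N^{-1/2} \max_{(W,L) \in \mathcal{S}} D(L/W), \]
with $C$ a large absolute constant. Then there are restrictions $\nu_{\tau}$ of $\nu$ to subsets of $\{ z : \tau \in \mathcal{N}(z) \}$, with $\sum_{\tau} \|\nu_{\tau}\| \geq N\|\nu\|/2$, such that
\[ \nu_{\tau}(P) \leq \Gamma (WL)^{1/2} \]
whenever $(W,L) \in \mathcal{S}$ and $P \in \mathcal{P}(W,L)$ has slope within $3/K$ of the centre of $\tau$. \end{lemma}

\begin{proof} For each $\tau$, start with the restriction of $\nu$ to $\{ z : \tau \in \mathcal{N}(z)\}$, and delete offending parallelograms one at a time until none is left. Suppose that more than half of the total mass $N\|\nu\|$ is deleted. Then one shape $(W,L)$ accounts for at least $N\|\nu\|/(2\#\mathcal{S})$ of it. The family $\mathcal{P}$ of deleted parallelograms of this shape satisfies
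\[ \#\mathcal{P} \leq N\|\nu\| \Gamma^{-1} (WL)^{-1/2}. \]
On a set of mass at least $\|\nu\|/(4\#\mathcal{S})$, each point is deleted by this shape for at least $N/(4\#\mathcal{S})$ intervals $\tau$. A given slope serves at most $7$ intervals, so each such point lies in $\gtrsim N/\#\mathcal{S}$ members of $\mathcal{P}$. Now \eqref{Ddef} gives $\Gamma \lesssim (\#\mathcal{S})^{5/2} N^{-1/2} D(L/W)$, which is false for large $C$. \end{proof}

The last lemma is a variant of the two-ends Furstenberg inequality of \cite{WW}. The condition on $[\nu]$ takes the place of the two-ends condition.

\begin{lemma} \label{Dsmall} For every $\epsilon>0$, $D(K) \leq C_{\epsilon}K^{\epsilon}$. \end{lemma}

\begin{proof} Suppose that $\vartheta = \limsup_{K \to \infty} \log D(K)/\log K$ is positive. Take a sequence of examples with
\[ N^{3/2}\|\nu\| \approx K^{\vartheta} \, \#\mathcal{P} \, (WL)^{1/2}, \]
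where the losses in this proof are $K^{o(1)}$. For each $z$, choose a set $S(z)$ of $N$ slopes of members of $\mathcal{P}$ containing $z$.

Prune the dyadic tree of $S(z)$, from the finest scale upwards, so that its branching is constant up to a factor of two at each of the scales $K^{-j/J}$, $0 \leq j \leq J$. If $J \to \infty$ slowly enough, this keeps $\gtrapprox N$ slopes and there are $K^{o(1)}$ branching patterns. Restrict $\nu$ to one pattern carrying mass $\gtrapprox \|\nu\|$, and pass to a subsequence. There is then a nondecreasing $1$-Lipschitz function $n$ on $[0,1]$, with $n(0)=0$ and $N \approx K^{n(1)}$, having the following property. Uniformly in $z$ and $v$, the set $S(z)$ meets $\approx K^{n(v)}$ dyadic intervals of length $\sim K^{-v}$ and has $\approx K^{n(1)-n(v)}$ elements in each. By \eqref{Dtrivial}, $n(1)>0$.

Let
\[ \bar{s} = \sup_{0 \leq v<1} \frac{n(1)-n(v)}{1-v} \in (0,1], \]
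and fix $s \in (0,\bar{s})$ with $\bar{s}-s \leq \vartheta/3$. Let $v_1$ minimise $n(v)-sv$ on $[0,1]$. Then $v_1<1$, and
\begin{equation} \label{lastpiece} n(v)-n(v_1) \geq s(v-v_1) \quad (v_1 \leq v \leq 1), \qquad n(1)-n(v_1) \leq \bar{s}(1-v_1). \end{equation}
Let $K_1 \sim K^{v_1}$ be dyadic, and let $\delta = K_1/K$. Assign to each $z$ a fixed number $N_1 \approx K^{n(v_1)}$ of intervals $\tau$ of length $1/K_1$ meeting $S(z)$. Apply Lemma~\ref{pruning} with the shapes $(W',K_1W')$, $W \leq W' \leq L/K_1$. It gives measures $\nu_{\tau}$, with $\Gamma \approx D(K_1)N_1^{-1/2}$.

Fix $\tau$, and fix $Q \in \mathcal{P}(L/K_1,L)$ with $\nu_{\tau}(Q)>0$ whose slope is the left endpoint of $\tau$. Map $Q$ affinely to the unit square. The members of $\mathcal{P}$ with slope in $\tau$ which meet $Q$ become $\delta$-tubes. By \eqref{lastpiece}, the slopes of those through $\nu_{\tau}$-a.e.~point have $(\delta,s)$-content $\gtrapprox 1$. The normalised image of $\nu_{\tau}|_Q$ satisfies the ball condition of Lemma~\ref{translates} with $\alpha=1$ and $A \sim \Gamma L K_1^{-1/2}/\nu_{\tau}(Q)$. Since $\gamma(s,1) = (3s+1)/2$, the number of these members is
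\[ \gtrsim \delta^{\vartheta/4 - (3s+1)/2} \, \frac{\nu_{\tau}(Q) K_1^{1/2}}{\Gamma L}. \]
Each member of $\mathcal{P}$ is counted for $O(1)$ pairs $(\tau,Q)$. Summing gives
\[ \#\mathcal{P} \, (WL)^{1/2} \gtrapprox \delta^{\vartheta/4 - 3s/2} D(K_1)^{-1} N_1^{3/2} \|\nu\|. \]
By \eqref{lastpiece}, $N \lessapprox N_1 \delta^{-\bar{s}}$. Therefore
\[ K^{\vartheta} \lessapprox D(K_1) \delta^{-3\vartheta/4} \lessapprox K^{\vartheta v_1 + 3\vartheta(1-v_1)/4}, \]
which is impossible because $v_1<1$. \end{proof}

\section{Proof of the weighted inequalities}

Let $\mathcal{C}(R)$ be the least constant such that $\int |Ef|^3 \, d\nu \leq \mathcal{C}(R) [\nu] \|f\|_2^3$ for all $\nu$ and $f$ as in Theorem~\ref{weighted}. The same constant works on any translate of $[-R,R]^2$.

For $K \geq 1$, define $[\nu]_{\xi_0,K}$ like $[\nu]$, but using the parallelograms with $W \geq K$, $L \geq KW$ and slope within $2/K$ of $\xi_0$. If $f$ is supported within $1/K$ of $\xi_0$, then
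\[ |Ef(x,t)| = K^{-1/2} \left\lvert Eg\left( \frac{x-\xi_0t}{K}, \frac{t}{K^2} \right) \right\rvert, \]
where $g$ is supported in $[-1,1]$ and $\|g\|_2 = \|f\|_2$. The image $\widetilde{\nu}$ of $\nu$ under this change of variables has $[\widetilde{\nu}] = K^{3/2}[\nu]_{\xi_0,K}$. Hence, if $\widetilde{\nu}$ is supported in a square of side $2r$,
\begin{equation} \label{rescale} \int |Ef|^3 \, d\nu \leq \mathcal{C}(r) [\nu]_{\xi_0,K} \|f\|_2^3. \end{equation}
Using \eqref{rescale} with $K=4$ on six intervals shows that the support of $f$ in the definition of $\mathcal{C}(R)$ can be enlarged to $[-3/2,3/2]$, at the cost of a constant factor.

Let $R$ be a power of $4$. Expanding $f$ in a Fourier series near each dyadic interval $\theta$ of length $R^{-1/2}$ gives the wave packet decomposition
\[ f = \sum_T c_T \phi_T, \qquad \phi_T(\xi) = R^{1/4} e^{-ib\xi} \psi\left( R^{1/2}(\xi-a) \right). \]
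Here $T=(b,a)$, $a$ is the centre of $\theta$, $b \in R^{1/2}\mathbb{Z}$, and $\psi \in C_c^{\infty}([-1,1])$ equals $1$ on $[-1/2,1/2]$. One has $\sum |c_T|^2 \lesssim \|f\|_2^2$, and $\| \sum_{T \in \mathbb{T}} c_T\phi_T \|_2^2 \lesssim \sum_{T \in \mathbb{T}} |c_T|^2$ for every subcollection $\mathbb{T}$. For $|t| \leq R$ and every $m$,
\[ |E\phi_T(x,t)| \lesssim_m R^{-1/4} \left( 1+R^{-1/2}|x-b-at| \right)^{-m}. \]
A packet is thus $O(R^{-100})$ beyond distance $R^{1/2+o(1)}$ from its line. Errors of this size are omitted below.

The refined decoupling theorem \cite[Theorem~4.2]{GIOW}, with the fact that $Ef$ is essentially constant at unit scale, gives the following. For each $\epsilon>0$ there is a $\kappa \in (0,\epsilon)$ with this property. Suppose that $|c_T| \sim c$ for $T \in \mathbb{T}$, that each point of $Y \subseteq [-R,R]^2$ is $R^{1/2+\kappa}$-incident to at most $M$ of the lines of $\mathbb{T}$, where $M \geq 1$, and that $\nu$ has mass $O(1)$ on unit squares. Then
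\begin{equation} \label{refined} \int_Y \Big\lvert \sum_{T \in \mathbb{T}} c_T E\phi_T \Big\rvert^6 \, d\nu \lesssim_{\epsilon} R^{\epsilon} M^2 c^6 \, \#\mathbb{T}. \end{equation}

\begin{proof}[Proof of \eqref{affine} of Theorem~\ref{weighted}] Let $\Theta = \limsup_{R \to \infty} \log \mathcal{C}(R)/\log R$. If $[\nu] \leq 1$ then $\|\nu\| \lesssim R$, so $\Theta \leq 1$. Suppose that $\Theta>0$, and put $\epsilon = \Theta/10$. Take a sequence of powers $R$ of $4$, with $\|f\|_2=1$, $[\nu] \leq 1$ and $\int |Ef|^3 \, d\nu \approx R^{\Theta}$. Note that $\mathcal{C}(r) \lessapprox r^{\Theta}$ for $1 \leq r \leq R$.

Call a probability measure on a bounded set \emph{uniform} if, for every dyadic $\rho \in [R^{-1/2},1]$, the largest mass of a dyadic $\rho$-square times the number of such squares meeting the set is $\lessapprox 1$. Given any probability measure on a bounded set, sort the points by the dyadic sizes of the masses of the squares containing them, at the scales $R^{-j/(2J)}$ with $0 \leq j \leq J$. Discard squares of mass below $R^{-10}$. If $J \to \infty$ slowly, there are $R^{o(1)}$ classes, and every class of mass $\gtrapprox 1$ is uniform after normalisation.

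Discard the packets with $|b|>10R$ or $|c_T|<R^{-10}$, and sort the rest by the dyadic size of $|c_T|$. Subdivide each class as above, using normalised counting measure on the parameters $(b/R,a)$. For one of the resulting classes $\mathbb{T}$, on which $|c_T| \sim c$, the function
\[ u = \sum_{T \in \mathbb{T}} c_T E\phi_T \]
satisfies $\int |u|^3 \, d\nu \gtrapprox R^{\Theta}$. The definition of $\Theta$ forces $c^2 \#\mathbb{T} \approx 1$. It follows that the normalised counting measure $\omega$ on the parameters of $\mathbb{T}$ is uniform. Next restrict $\nu$ to a set $X$ such that
\begin{equation} \label{level} |u| \sim h \text{ on } X, \qquad h^3\|\nu\| \approx R^{\Theta}, \end{equation}
and such that the normalised image $\mu$ of $\nu$ under $z \mapsto z/R$ is uniform on $X/R$. In particular, $h \geq R^{-1}$.

After passing to a subsequence, the numbers of $R^{-v}$-squares meeting $X/R$ and the parameter set of $\mathbb{T}$ are $\approx R^{H(v)}$ and $\approx R^{H^*(v)}$ respectively. This holds uniformly for $0 \leq v \leq 1/2$, with Lipschitz functions $H$ and $H^*$. Let
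\[ \alpha = \inf_{0<v \leq 1/2} \frac{\min\{H(v),H^*(v)\}}{v}. \]
By uniformity,
\begin{equation} \label{frostman} \mu(B(z,\rho)) + \omega(B(z,\rho)) \lessapprox \rho^{\alpha}, \qquad z \in \mathbb{R}^2, \quad R^{-1/2} \leq \rho \leq 1. \end{equation}

\emph{Case 1: $\alpha \geq 3/2$.} Let $\kappa$ be as in \eqref{refined}. By Lemma~\ref{threehalves} and Chebyshev's inequality, on a set of mass at least $\|\nu\|/2$ each point is $R^{1/2+\kappa}$-incident to $\lessapprox R^{\kappa-1/2}\#\mathbb{T}$ lines. By \eqref{refined}, $h^6\|\nu\| \lessapprox R^{3\epsilon-1}$. Since $\|\nu\| \lesssim R$, this and \eqref{level} give $2\Theta \leq 3\epsilon$, a contradiction.

From now on $\alpha<3/2$. Let $s = \alpha/3+\epsilon$, so that $0<s<1$ and
\[ \gamma(s,\alpha) = \min\left\{ \frac{4\alpha}{3}+\epsilon, \ \alpha+\frac{3\epsilon}{2}, \ 1+\frac{\alpha}{3}+\epsilon \right\} \geq \alpha+\epsilon. \]
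Fix $v \in (0,1/2]$ with $\min\{H(v),H^*(v)\} < (\alpha+\epsilon/2)v$, and let $\delta \sim R^{-v}$ be dyadic, with $\delta \geq R^{-1/2}$. Let $\eta$ be given by Lemma~\ref{translates} for $s$, $\alpha$ and $\epsilon/4$.

Call $z \in X$ and $T \in \mathbb{T}$ \emph{close} if they are $R\delta^{1-\eta}$-incident. Otherwise the packet $T$ is negligible at $z$. The \emph{pencil} of $z$ is the set of slopes of the lines close to $z$. The pencil of $T$ is the set of values $t/R$ for which some $(x,t) \in X$ is close to $T$. Call a pencil \emph{thin} if its $(\delta,s)$-content is less than $\delta^{\eta}$. A thin pencil has a cover by disjoint dyadic intervals in which
\begin{equation} \label{cover} \text{each length } 1/K \text{ has } \delta^{-\eta} \leq K \leq \delta^{-1} \text{ and occurs at most } K^s \text{ times.} \end{equation}

\emph{Case 2: $H^*(v)<(\alpha+\epsilon/2)v$.} Suppose that the points whose pencils are not thin have $\mu$-measure at least $\delta^{\epsilon/8}$. Then \eqref{frostman} and Lemma~\ref{translates}, with $A \approx \delta^{-\epsilon/8}$, give $R^{H^*(v)} \gtrapprox \delta^{-\alpha-5\epsilon/8}$, which is false. So most points have thin pencils.

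Let $u_{\tau}$ be the part of $u$ coming from packets with slope in $\tau$. At a point $z$ with a thin pencil, $u(z)$ is the sum of the $u_{\tau}(z)$ over the intervals of its cover. By pigeonholing, there are a $K$ as in \eqref{cover}, an $N \leq K^s$, and a set of mass $\gtrapprox \|\nu\|$ on which each point has $N$ intervals $\tau$ of length $1/K$ with $|u_{\tau}(z)| \gtrapprox h/N$.

Apply Lemma~\ref{pruning} on this set, with all shapes satisfying $WL \leq R^4$. Let $\xi_{\tau}$ be the centre of $\tau$. By Lemma~\ref{Dsmall},
\[ [\nu_{\tau}]_{\xi_{\tau},K} \lessapprox N^{-1/2}. \]
Indeed, a parallelogram in the definition of the left-hand side is covered by $O(1)$ of those treated in Lemma~\ref{pruning}, unless $WL \gtrsim R^4$, in which case $\|\nu\| \lesssim R$ suffices.

For each $\tau$, cover $[-R,R]^2$ by disjoint $(R/K) \times 2R$ parallelograms $Q$ of slope $\xi_{\tau}$. On $Q$ one has $u_{\tau} = Ef_{\tau,Q}$, where $f_{\tau,Q}$ is the sum of the packets with slope in $\tau$ passing within $R^{1+o(1)}/K$ of $Q$. This function is supported within $1/K$ of $\xi_{\tau}$. By \eqref{frostman} for $\omega$,
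\[ \|f_{\tau,Q}\|_2^2 \lessapprox K^{-\alpha}, \qquad \sum_{\tau,Q} \|f_{\tau,Q}\|_2^2 \lessapprox 1. \]
Applying \eqref{rescale} with $r = R/K^2$ gives
\[ h^3\|\nu\| \lessapprox N^2 \sum_{\tau,Q} \int_Q |u_{\tau}|^3 \, d\nu_{\tau} \lessapprox N^{3/2} K^{-\alpha/2} \left( R/K^2 \right)^{\Theta} \leq K^{3\epsilon/2-2\Theta} R^{\Theta}. \]
Since $K \geq \delta^{-\eta}$ is at least a fixed power of $R$, this contradicts \eqref{level}.

\emph{Case 3: $H(v)<(\alpha+\epsilon/2)v$.} With the roles of points and lines exchanged, Lemma~\ref{translates} shows that the lines whose pencils are not thin have $\omega$-measure less than $\delta^{\epsilon/8}$. By the definition of $\Theta$, the sum of their packets has third moment $\lessapprox \delta^{3\epsilon/16}R^{\Theta}$ with respect to $\nu$. So the sum over the other packets has modulus $\gtrsim h$ outside a set of mass $o(\|\nu\|)$.

For each of these other $T$, fix a cover as in \eqref{cover}, and let $\mathcal{J}_K(T)$ be the union of its intervals of length $1/K$. If $(x,t) \in X$ is close to $T$, then $t/R \in \mathcal{J}_K(T)$ for exactly one $K$. Hence, for some $K$ as in \eqref{cover},
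\begin{equation} \label{fewtimes} \Big\lvert \sum_{T \, : \, t/R \in \mathcal{J}_K(T)} c_T E\phi_T(x,t) \Big\rvert \gtrapprox h \end{equation}
on a set of mass $\gtrapprox \|\nu\|$.

On a dyadic square $Q$ of side $R/K$, the sum in \eqref{fewtimes} equals $Ef_Q$, where $f_Q$ keeps only those of its packets which pass within $R^{1+o(1)}/K$ of $Q$. Each packet is used for $\lessapprox K^s$ squares, so
\[ \sum_Q \|f_Q\|_2^2 \lessapprox K^s. \]
There are thus $\lessapprox K^{\alpha-\epsilon}$ squares with $\|f_Q\|_2^2 > K^{s-\alpha+\epsilon}$. By \eqref{frostman} they have total mass $\lessapprox K^{-\epsilon}\|\nu\|$, and they can be discarded. Summing over the remaining squares gives
\[ h^3\|\nu\| \lessapprox (R/K)^{\Theta} \sum_Q \|f_Q\|_2^3 \lessapprox (R/K)^{\Theta} K^{s+(s-\alpha+\epsilon)/2} = K^{2\epsilon-\Theta}R^{\Theta}. \]
This contradicts \eqref{level} as well. Therefore $\Theta \leq 0$. \end{proof}

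\begin{proof}[Proof of \eqref{balls} of Theorem~\ref{weighted}] It may be assumed that $R$ is large, that $\|f\|_3=1$, and that $f$ is supported in a dyadic interval of length $1$. Points where $|Ef| \leq R^{-1}$ can be ignored. Let $0<\eta<1/6$, let $M \sim R^{\eta}$ be dyadic, and write $f_{\tau} = f1_{\tau}$.

For each remaining $z$, select a dyadic interval $\tau$ of length at most $1$ maximising $|\tau|^{-\eta}|Ef_{\tau}(z)|$. Since $|Ef_{\tau}| \leq |\tau|^{2/3}$, the selected interval has $|\tau| \geq R^{-2}$, and so $|Ef(z)| \leq R^{2\eta}|Ef_{\tau}(z)|$. Each of the $M$ dyadic subintervals $\tau'$ of length $|\tau|/M$ has $|Ef_{\tau'}(z)| \leq M^{-\eta}|Ef_{\tau}(z)|$. Consequently at least $M^{\eta}/2$ of them satisfy
\begin{equation} \label{broad} |Ef_{\tau'}(z)| \geq |Ef_{\tau}(z)|/(2M). \end{equation}
Fix $\tau$, of length $1/K$, and a dyadic number $h$. Let $\nu'$ be the restriction of $\nu$ to the points which select $\tau$ and have $|Ef_{\tau}| \sim h$. There are $O(\log R)$ values of $K$ and of $h$, so it suffices to prove that
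\begin{equation} \label{onetau} h^3\|\nu'\| \lesssim R^{C\eta}\|f_{\tau}\|_3^3. \end{equation}

For each $\tau'$, start with $\nu'$ and successively delete any $P \in \mathcal{P}(W,L)$ whose slope is within $3|\tau'|$ of the centre $\xi_{\tau'}$ of $\tau'$, and whose remaining mass $m_P$ exceeds $M^2K^{1/2}(WL)^{1/2}$. Only $O(\log^2 R)$ shapes can occur. The resulting measure $\nu_{\tau'}$ satisfies
\begin{equation} \label{light} [\nu_{\tau'}]_{\xi_{\tau'},KM} \lesssim M^2K^{1/2}. \end{equation}

Consider a deleted $P$. The deleted parallelograms $P'$ of the same shape which meet $P$ lie in a ball of radius $O(L)$, and the portions deleted for any one subinterval are disjoint. Their number is therefore
\[ \lesssim \frac{ML}{M^2K^{1/2}(WL)^{1/2}}. \]
If the subintervals responsible for $P$ and $P'$ are at least $10|\tau'|$ apart, then $P \cap P'$ has diameter $O(KMW)$, and hence mass $O(KMW)$. These intersections cover a part of $P$ of mass $\lesssim K^{1/2}(WL)^{1/2} \leq M^{-2}m_P$. Since $\sum_P m_P \leq M\|\nu'\|$, the union of all such intersections has $\nu'$-mass $\lesssim \|\nu'\|/M$.

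A point outside this union is deleted for $O(1)$ subintervals per shape, and so for fewer than $M^{\eta}/2$ in total. It therefore survives for some $\tau'$ satisfying \eqref{broad}. By \eqref{rescale}, \eqref{light} and part \eqref{affine},
\[ h^3\|\nu'\| \lesssim M^3 \sum_{\tau'} \int |Ef_{\tau'}|^3 \, d\nu_{\tau'} \lesssim R^{\eta}M^5K^{1/2} \sum_{\tau'} \|f_{\tau'}\|_2^3. \]
H\"older's inequality gives $\|f_{\tau'}\|_2^3 \leq K^{-1/2}\|f_{\tau'}\|_3^3$, and \eqref{onetau} follows. \end{proof}

\section{Proof of convergence and of the decay rates}

A compactly supported function in $C^s$, or in $W^{s,p}$ with $p>3$, belongs to $W^{s',3}$ for all $s'<s$. In view of Section~\ref{divsection}, parts \eqref{pos} and \eqref{sob} of Theorem~\ref{main} thus reduce to proving \eqref{conv} for compactly supported $f \in W^{s,p}$, where $1 \leq p \leq 3$ and $s>1/(2p)$.

\begin{proof}[Proof of \eqref{pos} and \eqref{sob} of Theorem~\ref{main}] Let $g$ be supported in $[-1,1]$, let $0<T \leq 1$, and fix $C \geq 1$. Expanding the square in the kernel gives
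\begin{equation} \label{pseudo} \left\lvert e^{it\Delta}g(x) \right\rvert = (4\pi t)^{-1/2} \left\lvert Eg\left( -\frac{x}{2t}, -\frac{1}{2t} \right) \right\rvert. \end{equation}
Given a measurable function $t(x) \in [T,2T]$, let $\nu$ be the image of $T^{-1}dx$ on $[-C,C]$ under $x \mapsto -(x,1)/(2t(x))$. This measure is supported in a square of side $O(1/T)$. The variable $x$ is the ratio of the two coordinates, which is $O(T)$-Lipschitz on the relevant region. Hence $\nu(B(z,r)) \lesssim r$. Theorem~\ref{weighted}\eqref{balls} gives
\[ \int_{-C}^C \left\lvert e^{it(x)\Delta}g(x) \right\rvert^3 dx \lesssim T^{-1/2-\epsilon}\|g\|_3^3. \]
Interpolate with the trivial $L^1$ bound $T^{-1/2}$, and rescale. For $g$ supported in an interval $I$ with $|I|^2 \geq T$, the result is
\begin{equation} \label{localmax} \Big\lVert \sup_{T \leq t \leq 2T} \left\lvert e^{it\Delta}g \right\rvert \Big\rVert_{L^p(CI)} \lesssim \left( |I|^2/T \right)^{\frac{1}{2p}+\epsilon} \|g\|_p, \qquad 1 \leq p \leq 3. \end{equation}

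For $\lambda \geq 1$, let $P_{\lambda}$ be a smooth Fourier cutoff to $|\xi| \lesssim \lambda$, with kernel $\varphi_{\lambda} = \lambda\varphi(\lambda \, \cdot)$. It will be shown that, for $g$ supported in $[-2,2]$,
\begin{equation} \label{freqmax} \Big\lVert \sup_{0<t<1} \left\lvert e^{it\Delta}P_{\lambda}g \right\rvert \Big\rVert_{L^p([-C,C])} \lesssim \lambda^{\frac{1}{2p}+\epsilon}\|g\|_p. \end{equation}
By integration by parts, the kernel of $e^{it\Delta}P_{\lambda}$ is $O(\lambda(1+\lambda|x|)^{-2})$ if $t \leq \lambda^{-2}$, or if $|x|$ exceeds a large multiple of $\lambda t$. It therefore suffices to treat $t \in [T,2T]$ for each dyadic $T \in [\lambda^{-2}/2,1]$. Let $\ell = \min\{\lambda T,1\}$, so that $1 \lesssim \ell^2/T \leq \lambda$.

Cover $[-C,C]$ by intervals $I$ of length $\ell$. On $I$, the kernel bound allows $g$ to be replaced by its restriction $g_I$ to a fixed large multiple of $I$. Then
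\[ \left\lvert e^{it\Delta}P_{\lambda}g_I(x) \right\rvert \lesssim \int_{|y| \leq \ell} |\varphi_{\lambda}(y)| \left\lvert e^{it\Delta}g_I(x-y) \right\rvert dy + (\lambda\ell)^{-1}T^{-1/2}\|g_I\|_1. \]
The supremum in $t$ of the first term is controlled by \eqref{localmax}. The second term has $L^p(I)$ norm $\lesssim \|g_I\|_p$. Summing over $I$ and $T$ proves \eqref{freqmax}.

By scaling, it may be assumed that $f$ is supported in $[-1,1]$. Let $f = \sum_{\lambda \geq 1} f_{\lambda}$ be its Littlewood--Paley decomposition, with $P_{\lambda}f_{\lambda} = f_{\lambda}$. Then $\|f_{\lambda}\|_p \lesssim \lambda^{-s}$ and $\|f_{\lambda}\|_{L^1(|x|>2)} \lesssim \lambda^{-10}$, while $e^{it\Delta}P_{\lambda}$ maps $L^1$ to $L^{\infty}$ with norm $O(\lambda)$. By \eqref{freqmax},
\[ \sum_{\lambda} \sup_{0<t<1} \left\lvert e^{it\Delta}f_{\lambda}(x) \right\rvert < \infty \qquad \text{for a.e.~} x. \]
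The series $\sum f_{\lambda}$ converges in $L^1$, so $e^{it\Delta}f = \sum e^{it\Delta}f_{\lambda}$ pointwise for $t>0$. Each term tends to $f_{\lambda}$ as $t \to 0$, and dominated convergence gives \eqref{conv}. \end{proof}

\begin{proof}[Proof of \eqref{decay} of Theorem~\ref{main}] Let $\nu$ be as in the definition of $\sigma_p$. Let $\widetilde{\nu}$ be the image of $R\nu$ under $(x,t) \mapsto (-Rx,2Rt)$. Then $\widetilde{\nu}(B(z,r)) \lesssim r$ and $\|\widetilde{\nu}\| \lesssim R$. For $f$ supported in $[-1,1]$, H\"older's inequality and Theorem~\ref{weighted}\eqref{balls} give
\[ \left\lvert \int f(\xi) \widehat{\nu}(R\xi,R\xi^2) \, d\xi \right\rvert \leq R^{-1} \int |Ef| \, d\widetilde{\nu} \lesssim R^{-1/3+\epsilon}\|f\|_3. \]
Thus $\sigma_p \geq 1/3$ for $p \leq 3/2$. Interpolation with $|\widehat{\nu}| \lesssim 1$ gives $\sigma_p \geq 1/(2p)$ for $p \geq 3/2$.

A multiple of length measure on a vertical segment has $|\widehat{\nu}(R\xi,R\xi^2)| \gtrsim 1$ for $|\xi| \leq R^{-1/2}$, so $\sigma_p \leq 1/(2p)$. Since $\sigma_p \leq \sigma_1$, it remains to show that $\sigma_1 \leq 1/3$.

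Let $\sigma<\sigma_1$. Write $|Eg|$ as $Eg$ times a unimodular function, and split that function into four nonnegative parts. By duality,
\[ \int |Eg| \, d\nu \lesssim R^{1-\sigma}\|g\|_{\infty} \]
for all $g$ supported in $[-1,1]$ and all $\nu$ on $[-R,R]^2$ with $\nu(B(z,r)) \leq r$ for every ball. Apply this to the measure constructed after \eqref{pseudo}. After a fixed rescaling, it follows that for $g$ supported in $[-3,3]$,
\[ \int_0^2 \sup_{t \sim 1/R} \left\lvert e^{it\Delta}g(x) \right\rvert dx \lesssim R^{1/2-\sigma}\|g\|_{\infty}. \]
The function $g_k$ in \eqref{onescale} has $\|g_k\|_{\infty} \leq R^{-1/6}$, and it makes the left-hand side $\gtrsim 1/\log R$. Hence $\sigma \leq 1/3$. \end{proof}

\begin{remark} The averaged boost in Section~\ref{divsection} works in every dimension. I do not know the critical H\"older exponent in $\mathbb{R}^n$ for any $n \geq 2$, since the proof of Theorem~\ref{weighted} depends on the duality between points and lines in the plane. \end{remark}

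\end{document}
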